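\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}\newcommand{\A}{\mathcal A}\newcommand{\G}{\mathcal G}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Pp}{\mathbb P}
\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\mathbf a}\newcommand{\bx}{\mathbf x}\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Filt}{Filt}

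\begin{document}
\title{The sigma model on the moduli space of Higgs bundles\\ and the elliptic Calogero--Moser system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Motivation: the sigma model}

When the Riemann surface $\Sigma$ shrinks, $N=4$ Yang--Mills theory on $\Sigma\times C$ becomes a sigma model on $C$ whose target is Hitchin's moduli space of Higgs bundles on $\Sigma$ \cite{BJSV}. Hausel's thesis \cite{Hau} studies the cohomology of this space in order to prepare the calculation of that model, and leaves the calculation itself for the future. Here we carry it out, in every rank and genus.

The moduli space is holomorphic symplectic, so its curve counts vanish unless one works equivariantly for the scaling of the Higgs field. The equivariant parameter is the mass of the $N=2^*$ theory, whose Seiberg--Witten geometry is the elliptic Calogero--Moser system \cite{DW,Mart}. Physics therefore suggests \cite{LNS,NS} that this system should solve the sigma model.

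Generators of the ordinary cohomology ring were found by Hausel and Thaddeus \cite{HT} in rank two and by Markman \cite{Mar} in general. For stable bundles the intersection numbers are given by the residue formula of Jeffrey and Kirwan \cite{JK}, and the rank two quantum ring is due to Mu\~noz \cite{Mun}. For Higgs bundles Nesterov \cite{Nes1,Nes2} constructed the theory of quasimaps and studied invariants of genus one, guided by the rank two calculations of Manschot and Moore \cite{MM}. See also the recent preprint \cite{JT}. We know of no published calculation of the quantum ring in arbitrary rank.

\subsection{Statement of the problem}

Let $\Sigma$ have genus $g\ge2$, let $n\ge2$, and let $d$ be prime to $n$. We write $\M$ for the moduli space of stable trace-free Higgs bundles $(E,\Phi)$ of rank $n$ with fixed determinant of degree $d$. Its dimension is $(n^2-1)(2g-2)$. The torus $T=\C^*$ scales $\Phi$ with weight $\hbar$, and $\Gamma=\mathrm{Jac}(\Sigma)[n]$ acts by tensor product. Let $\theta$ be the ample generator of the Picard group, and count a rational curve with weight $q^{\deg\theta}$. Put
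$$A=H_T^*(\M;\C)^\Gamma\otimes_{\C[\hbar]}\C(\hbar)[[q]],\qquad \langle f\rangle=\int_\M f,$$
where $A$ carries the small quantum product and the integral is defined by localization. If the determinant is not fixed, the whole quantum ring is $A\otimes H^*(\mathrm{Jac}(\Sigma))$.

\begin{problem}
Find generators of $A$ and calculate the correlator $\langle h\rangle$ of every quantum polynomial $h$ in them.
\end{problem}

A solution also gives all the relations, since $h=0$ in $A$ exactly when $\langle hh'\rangle=0$ for all monomials $h'$.

Let $\sigma\in H_\Sigma=H^*(\Sigma;\C)$ be the class of a point and put
$$\eps=(2-2g)\sigma,\qquad m=\hbar-\eps/2 .$$
Functions are evaluated on even $H_\Sigma$-valued arguments by Taylor expansion about the $H^0$-components.

Put $q=e^{2\pi i\tau}$ and $t=2\pi in\tau$, and let $\wp$ be the Weierstrass function of $\Lambda=2\pi i\Z+t\Z$. Positions $x$ lie in $\C^n$ modulo the diagonal, momenta $y$ lie in $\ft=\{\sum y_i=0\}$, and $x_{ij}=x_i-x_j$. The Calogero--Moser Hamiltonians are obtained from the elementary symmetric polynomials $e_k$ by
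\begin{equation}\label{ham}
H_k(x,y)=\exp\Big(m^2\sum_{i<j}\wp(x_{ij})\,\partial_{y_i}\partial_{y_j}\Big)e_k(y),\qquad 2\le k\le n .
\end{equation}
They Poisson commute \cite{OP,OS}. By Lemma~\ref{action} the equations $H_k(x,\partial_xS)=u_k(a)$ have a unique formal solution at large $a\in\ft$,
$$S(x;a)=a\cdot x+O(a^{-1}),\qquad u_k(a)=e_k(a)+\cdots,$$
with $S$ odd in $x$ and $S-a\cdot x$ periodic under $2\pi i\Z^n$. Set
$$W(x;a)=\exp\int_\Sigma\Big(S+\frac\eps2\log\det\frac{\partial^2S}{\partial x\,\partial a}\Big).$$

Let $J\subset\mathrm{Jac}(\Sigma)^n$ be the kernel of the sum, and let $\psi_i\in H^1(\Sigma)\otimes H^1(J)$ be the class of the $i$-th Poincar\'e bundle. For $\delta\in\ft$ with all $\delta_i\in\Z-d/n$ put
$$\ba=a+\psi+\delta\sigma,\qquad
\Theta(\xi,\delta)=\prod_{i=1}^{n-1}\tfrac12\big(\sgn\re(\xi_i-\xi_{i+1})-\sgn(\delta_1+\dots+\delta_i)\big).$$
If $h$ is a polynomial in symbols $u_k(\gamma)$, $\gamma\in H_\Sigma$, let $h(\ba)$ be its value at $u_k(\gamma)=\int_\Sigma\gamma\,u_k(\ba)$. Define
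\begin{equation}\label{kernel}
K_h(x,x')=\sum_{w,w',l,\delta}\Theta(wx+w'x'-tl,\delta)\ \Res_a\int_Jh(\ba)\,W(wx-tl;\ba)\,W(w'x';\ba).
\end{equation}
Here $w,w'\in S_n$ and $l\in\Z^n/\Z(1,\dots,1)$, and $\Res_a$ is the coefficient of $\prod_{i\ge2}a_{1i}^{-1}$ in the region $|a_{12}|\ll\dots\ll|a_{1n}|$. For general real parts the series converges absolutely, and it can be summed in closed form by \eqref{kron}.

\begin{theorem}\label{main}
There are classes $u_k(\gamma)\in A$, for $2\le k\le n$ and linear in $\gamma\in H_\Sigma$, with the following properties.

{\rm(a)} They generate $A$. Modulo $q$ they are $\int_\Sigma\gamma H_k$, where $\wp$ is replaced by $1/12$ and $y$ by the Chern roots of the normalized universal bundle. Moreover $u_2(1)-\theta/n\in\hbar\,\C[[q]]$.

{\rm(b)} For every polynomial $h$ in these classes,
$$\langle h\rangle=\frac{\hbar^{-(n-1)(2n+1)(g-1)}}{n\prod_{k=2}^nk^{(2k-1)(2g-2)}}\ \lim_{x,x'\to0}\ \prod_{i<j}(x_{ij}x'_{ij})^{2g-2}\,K_h(x,x').$$
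\end{theorem}

The points of $\operatorname{Spec}A$ are the vacua of the sigma model. Our second result says that they obey a Bohr--Sommerfeld rule. Give $\hbar$ a non-zero value and $q$ a small non-zero value. Let $X_u$ be the level set $\{H_k=u_k\}$, for $m=\hbar$, in the phase space of $n$ distinct points of $\C/\Lambda$ modulo translation. Let $\chi$ be the character of $\Lambda$ with $\chi(2\pi i)=e^{-2\pi id/n}$ and $\chi(t)=1$. For a loop $c$ in $X_u$ along which $x$ moves by $\lambda\in\Lambda^n$, put $\chi(c)=\chi(\sum\lambda_i)$ and $I_c(u,m)=\oint_cy\cdot dx$.

\begin{theorem}\label{vacua}
Let $A'$ be a local factor of $A$, on which $u_k(\sigma)$ and $u_k(1)$ have eigenvalues $u_k$ and $\dot u_k$. Define $\bu_k\in H_\Sigma\otimes A'$ by $\int_\Sigma\gamma\bu_k=u_k(\gamma)$. If the scheme $X_u$ is smooth and connected, then $\exp\int_\Sigma I_c(\bu,m)=\chi(c)$ in $A'$ for every loop $c$. In particular
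$$\exp\Big(\sum_k\dot u_k\frac{\partial I_c}{\partial u_k}+(g-1)\frac{\partial I_c}{\partial m}\Big)=\chi(c).$$
\end{theorem}

The formula also shows that the correlators are modular forms (Corollary~\ref{modular}).

\subsection{Structure of the proof}

Part I collects the results that we quote. A rational curve in $\M$ is a Higgs sheaf on $\Sigma\times\Pp^1$, and our main device is to add full flags over $0$ and $\infty$. In Section~\ref{flag} we calculate the class which a flag inserts. Its leading pole is a scalar, so no information is lost. Once the flags are present, nothing of rank greater than one is stable when $\Pp^1$ is small. Wall-crossing therefore reduces every integral to rank one (Section~\ref{walls}). The rank one integrals are Calogero--Moser wave functions. We find their limit in Section~\ref{limit} and prove Theorem~\ref{main} in Section~\ref{proof}.

Several ideas have earlier sources. Crossing walls from an empty chamber of a ruled surface appears in \cite{GZ}, and the evaluation of wall-crossing terms by instanton counting in \cite{GNY}. The combinatorics of Section~\ref{walls} is Joyce's \cite{Joy}. Quantum tautological classes come from \cite{Oko,PSZ}.

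\part{General facts}

\section{Higgs bundles and quasimaps}

\subsection{Universal classes and filtrations}\label{filt}

We normalize families of sheaves $E$ by formally tensoring with $(\det E)^{-1/n}$. A \emph{universal class} is a polynomial in the classes $\int_\Sigma\gamma\,c_k(E)$; an example is $\theta=n\int_\Sigma c_2(E)$. The $\C[\hbar]$-module $H_T^*(\M)$ is free, and the universal classes span its $\Gamma$-invariant part \cite{Mar}. The Hitchin map $\pi:\M\to B=\bigoplus_{k=2}^nH^0(K^k)$ is flat and projective.

We regard Higgs sheaves as compactly supported sheaves on $T^*\Sigma$. Consider filtrations of points of $\M$ by Higgs subsheaves, with $r$ non-zero graded pieces of given degrees and ranks $r_j\ge0$. They form a scheme $\Filt$, projective over $\M$. The trace-free filtered $\RHom(E,E)$ gives it a perfect obstruction theory of virtual dimension $\dim\M-(2g-2)\sum_{j<k}r_jr_k$. The traces on the groups $\Ext^2(\gr_j,\gr_j)$ map the obstruction sheaf onto a trivial bundle of rank $r-1$ and weight $\hbar$. By \cite{KL1} there is thus a reduced class with
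\begin{equation}\label{cosection}
[\Filt]^{\rm vir}=\hbar^{r-1}[\Filt]^{\rm red}.
\end{equation}

\subsection{Quasimaps}\label{quasi}

A quasimap from a curve $C$ to $\M$ is a flat family of Higgs sheaves over $C$, stable away from finitely many smooth unmarked points, up to twisting by line bundles on $C$. It is counted with weight $q^{\deg\theta}=\exp(-t\int\ch_2E)$. Quasimaps of degree zero are constant, and the others have positive degree.

We use the following results of Nesterov \cite{Nes1}, adapted to Higgs sheaves in \cite{Nes2}.\footnote{The rank is taken to be prime in \cite{Nes2} for the sake of the $PGL_n$ theory, which we do not use.} Spaces of stable quasimaps are proper over $B$ and have perfect obstruction theories. Their invariants are the Gromov--Witten invariants with arbitrarily many further insertions of $\mu(-\psi)$. Here $\psi$ is the cotangent line class, $\mu(z)$ is the polynomial part of $zI(z)-z$, and $I(z)$ is the count of quasimaps from $\Pp^1$ with a base point at $0$ only, localized for the rotation of $\Pp^1$ with weight $z$.

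By the Rees construction the fixed loci of this rotation are the schemes $\Filt$. So \eqref{cosection} shows that $I-1$ is divisible by $\hbar$. Since $I$ is homogeneous of degree zero, $\mu$ is a multiple of the unit. The string equation now shows that \emph{three-point quasimap invariants of genus zero are the structure constants of the quantum product}.

A \emph{flag} at a smooth point $p\in C$ is a filtration of $E|_{\Sigma\times p}$ by Higgs subsheaves with graded pieces $Q_1,\dots,Q_n$ of rank one, $Q_1$ being the subsheaf. Flags of given degrees form a projective scheme over the space of quasimaps. Deformations are governed by the trace-free parabolic $\RHom(E,E)$. This has no cohomology in degree $0$ because the general fibre is simple, and by Serre duality it has none in degree $3$. So flagged quasimaps have virtual classes too. We weight a flag by $\exp\int_\Sigma\sum_j\bx_jc_1(Q_j)$, with $E$ normalized. Here
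$$\bx=x+x^{(1)}+x^{(2)}\sigma$$
has values in $H_\Sigma\otimes\C^n$, and $x^{(1)},x^{(2)}$ are formal variables.

Take quasimaps from a parametrized $\Pp^1$, relative to $\infty$, and push forward to $\M$ by evaluation at $\infty$. With a flag at $0$ we get a series $\Psi(\bx)$ with coefficients in $A$. With a universal class $f$ inserted at $0$ we get $\hat f\in A$. As $\hat f\equiv f$ modulo $q$, the $\hat f$ span $A$. Finally let $\cZ(f)$ count quasimaps from $\Pp^1$ with flags at $0$ and $\infty$, weighted by $\bx$ and $\bx'$, and with $f$ inserted at any point. The degeneration formula (cf.\ \cite[\S6.5]{Oko}) gives
\begin{equation}\label{glue}
\cZ(f)=\langle\Psi(\bx)\,\hat f\,\Psi(\bx')\rangle .
\end{equation}

\section{Affine Laumon spaces}

In this section and in Section~\ref{limit}, $\eps$ is an independent variable. Put $x_{j+n}=x_j+t$. Let $X$ run through the monomials $e^{x_j-x_i}$ with $1\le i\le n$ and $j>i$, and set
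$$\Pi=\prod_X(1-X),\qquad \mathcal P=\sum_X\frac X{(1-X)^2}.$$
Then $\mathcal P-\sum_{i<j\le n}\wp(x_{ij})$ depends only on $t$. Consider the equation
\begin{equation}\label{heat}
\big(\eps z\,\partial_t+\tfrac12\eps^2\nabla_x^2-\hbar(\hbar-\eps)\mathcal P\big)Y=0 .
\end{equation}
The hyperplanes $\re x_{ij}\in\Z\re t$ cut out alcoves. In each alcove $\A$ we expand $\mathcal P$ in the $n$ simple monomials which are small there. For $\A_0=\{\re x_1>\dots>\re x_{n+1}\}$ these are the $e^{x_{j+1}-x_j}$. There is a unique solution
$$Y_\A(x;a)=e^{(a\cdot x-a^2t/2z)/\eps}\,Y^\circ_\A(x;a)$$
in which $Y_\A^\circ$ is a power series in the simple monomials with constant term $1$. The equation is invariant under permutations and Galilean transformations, so
\begin{equation}\label{galilei}
Y^\circ_{\A_0}\big(x;w^{-1}(a+lz)\big)=Y^\circ_{w\A_0-tl}(wx-tl;a).
\end{equation}

The affine Laumon space $\mathcal L_k$, for $k\in\mathbb N^n$, parametrizes framed torsion-free sheaves of rank $n$ on $\C^2$ with a flag along $\C\times0$. Let the coordinate directions have weights $\eps,z$ and let the framing have weights $a$. In our normalization the main theorem of \cite{Neg}, which was conjectured by Braverman, reads as follows.

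\begin{theorem}[Negu\c t]\label{negut}
Twist the tangent bundle by a character of weight $\hbar-\eps$. Then
$$\sum_ke^{\sum k_j(x_{j+1}-x_j)}\int_{\mathcal L_k}e\big(T\mathcal L_k\otimes\C_{\hbar-\eps}\big)=\Pi^{-\hbar/\eps}\,Y^\circ_{\A_0}(x;a).$$
\end{theorem}

\part{New results}

\section{The class of a flag}\label{flag}

Here we take $\bx=x$ and put $N=n(n-1)(g-1)$. Let $Z$ be the base change of $\pi$ along the finite map $H^0(K)\otimes\ft\to B$ which sends eigenvalues to their characteristic polynomial. It has pure dimension $\dim\M-N+n-1$. Over a general point the spectral curve $C$ is a union of $n$ sections $C_i$, any two meeting transversally in $2g-2$ points. Line bundles are dense in the fibre \cite{OdS}. So $Z$ is generically reduced, and its components $Z_\beta$ are indexed by the stable multidegrees $\beta$, which we normalize to have sum zero. Put
$$P(x)=\hbar^{n-1}\sum_\beta e^{\beta\cdot x}[Z_\beta]\in H_T^{2N}(\M).$$
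This is symmetric in $x$. Since $H^0(K^k)$ has weight $k\hbar$, flatness of $\pi$ gives
\begin{equation}\label{P0}
P(0)=\hbar^N\prod_{k=2}^nk^{(2k-1)(g-1)}.
\end{equation}

\begin{proposition}\label{psi}
Let $\Psi_0(x)=P(x)\prod_{i<j}\big(2\sinh(x_{ij}/2)\big)^{2-2g}$. Then $\Psi(x)=\sum_l\Psi_0(x-tl)$, expanded in $\A_0$. In particular $\prod_{i<j}x_{ij}^{2g-2}\,\Psi(x)$ is regular at $x=0$ with the scalar value $P(0)$, and a finite linear combination of the Fourier coefficients of $\Psi$ is a unit of $A$.
\end{proposition}

\begin{proof}
We localize for the rotation of $\Pp^1$. The equivariant version of $\Psi$ is a polynomial in $z$. It equals $(\mathrm{Id}+O(1/z))I_\Psi$, where $I_\Psi$ is the contribution of the fixed loci with no bubble at $\infty$. These loci parametrize filtrations $(F_j)_{j\in\Z}$ of $E\in\M$, up to $j\mapsto j+n$, in which the graded pieces in each class modulo $n$ have total rank one. The weight of such a filtration is
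$$\exp\sum_jx_j\big(\deg\gr_j-\tfrac dn\rk\gr_j\big).$$

The virtual normal bundle is a sum of copies of the complexes $\RHom(\gr_j,\gr_k)$ with non-zero $z$-weights. If $j\equiv k$ modulo $n$, these have rank zero. Otherwise the pairs $(j,k)$ and $(k,j)$ give complexes of the same even rank, tensored with the moving parts of $R\Gamma(\Pp^1,\cO(c))$ and $R\Gamma(\Pp^1,\cO(-c-1))$. The first has weights $z,\dots,cz$ in degree $0$, and the second has their negatives in degree $1$. So the Euler class is $1+O(1/z)$. Letting $z\to\infty$, we find that $\Psi(x)$ is the weighted sum of the push-forwards of the classes $[\Filt]^{\rm vir}$.

The reduced class in \eqref{cosection} has dimension $\dim\M-N+r-1$, and $\Filt$ maps to $\M$ through $Z$. Hence only filtrations with $r=n$ contribute. Their positions in $\Z$ are indexed by $l$, and each reduced class pushes forward to a combination of the $[Z_\beta]$.

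We find the coefficient of $[Z_\beta]$ at a general point, that is, at a line bundle $L$ on $C$. The filtrations of $L$ are
$$F_k=L\cdot J_k(-C_{k+1}-\dots-C_n),$$
where the $J_k\subset\cO_{T^*\Sigma}$ are ideals of finite colength $m_k$, with $J_0=J_n=\cO$ and $J_{k-1}(-C_k)\subset J_k$. So the fibre is a nested Hilbert scheme. Up to trivial summands the virtual tangent bundle restricts to
$$\sum_k\RHom(J_{k-1},J_k(C_k))-\sum_k\RHom(J_k,J_k),$$
as in \cite{GSY}. A virtual class depends only on the scheme and on the Chern classes of its virtual tangent bundle \cite{Sie}. So the coefficient is the virtual degree of this nested Hilbert scheme.

We compactify $T^*\Sigma$ to a ruled surface. The Thom--Porteous construction of \cite{GT}, with the curves held fixed, expresses the virtual degree as the integral over the product of the Hilbert schemes of points of
$$\prod_{k=1}^nc_{m_{k-1}+m_k}\big(R\Gamma(\cO(C_k))-\RHom(J_{k-1},J_k(C_k))\big).$$
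By \cite{CO} these Chern classes are the kernels of vertex operators. The canonical class has degree zero on each $C_k$, so their commutation relations give the generating function
$$\prod_{i<k}(1-e^{x_k-x_i})^{-C_i\cdot C_k},\qquad C_i\cdot C_k=2g-2.$$
When all $m_k$ vanish, $\gr_k$ has normalized degree $\beta_k+(2g-2)(k-\frac{n+1}2)$. Multiplying by the corresponding monomial we get $\Psi_0$, and so the formula for $\Psi$.

For $l\ne0$ the function $\Psi_0(x-tl)$ is regular along at least one of the hyperplanes $x_{ij}=0$, so it does not contribute to the value at $x=0$. Stability says that $\sum_{i\in I}\beta_i<(g-1)|I|(n-|I|)$ for proper subsets $I\neq\emptyset$. Therefore the sum over $l$ converges and $\Psi\equiv\Psi_0$ modulo $q$. Since $P(0)$ is a finite combination of Fourier coefficients of $\Psi_0$, the last assertion follows.
\end{proof}

\section{Wall-crossing}\label{walls}

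We now allow torsion-free sheaves $E$ of any rank $r$ on $\Sigma\times\Pp^1$, with $\Phi:E\to E\otimes K_\Sigma$. They carry invariant $n$-step filtrations over $0$ and $\infty$, whose graded pieces $Q_j$ and $Q'_j$ have rank at most one. In this section sheaves are not normalized, and determinant and trace are not fixed. The \emph{class} $v$ of such an object records the Chern characters of $E$, $Q_j$ and $Q'_j$.

Choose weights $\frac14>\lambda_1>\dots>\lambda_n>0$, and likewise $\lambda'_j$, linearly independent together with $1$ over $\mathbb Q$. Let $d(v)$ and $l(v)$ be the degrees along $\Sigma$ and $\Pp^1$. For $s>0$ put
\begin{align*}
p&=l+\sum(\lambda_j\rk Q_j+\lambda_j'\rk Q_j'),\qquad \mu_s=(d+sp)/r,\\
\Delta&=-\ch_2E-\sum(\lambda_j\deg Q_j+\lambda'_j\deg Q_j')+dp/r .
\end{align*}
We call $s$ a \emph{wall} for $v$ if some object of class $v$ is strictly $\mu_s$-semistable.

\begin{lemma}\label{finite}
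{\rm(i)} No class is a sum of three classes of positive rank and equal slope $\mu_s$.

{\rm(ii)} Semistable objects have $\Delta\ge0$. If $r,d,p$ are given and $\Delta$ is bounded, then the objects which are semistable for some $s$ form a bounded family and there are finitely many walls.

{\rm(iii)} If $r>1$, then no object of class $v$ is semistable for large $s$.
\end{lemma}

\begin{proof}
(i) The three vectors $(r_i,d_i,p_i)$ would be linearly dependent. The $p_i$ involve disjoint sets of weights, so the $d_i/r_i$ would be equal. Then the $p_i/r_i$ would be equal, which is impossible.

(ii) and (iii). A bundle on $\Pp^1$ with two flags is a direct sum of flagged line bundles, and their degrees $p$ are distinct. On a general fibre $\Pp^1$ the summand of largest degree is preserved by $\Phi$. If $r>1$ it destabilizes $E$ for large $s$. So a semistable object of rank $r>1$ becomes strictly semistable as $s$ increases. It is then an extension of semistable objects of classes $v_1,v_2$ of equal slope, and
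$$\Delta(v)=\Delta(v_1)+\Delta(v_2)+\frac{r_1r_2}r\Big|\frac{d_1}{r_1}-\frac{d_2}{r_2}\Big|\,\Big|\frac{p_1}{r_1}-\frac{p_2}{r_2}\Big| .$$
The last two factors are non-zero and lie in fixed discrete closed subsets of $\mathbb R$. In rank one $\Delta$ is a combination of colengths with positive coefficients. Both claims follow by induction on $r$.
\end{proof}

Away from the walls the stable objects have a moduli space $M_v(s)$, projective over an affine Hitchin base \cite{Yok}. For a semistable object $\Ext^3$ is dual to the space of endomorphisms which strictly lower both flags. A non-zero such map would raise the slope, so $\Ext^3=0$ and we have virtual classes.

Let $f$ be a polynomial in the K\"unneth components of the Chern characters of $E,Q_j,Q_j'$, invariant under twisting by line bundles from the base. At a wall $s_0$ we have
\begin{equation}\label{simple}
\int_{M_v(s_0-)}f-\int_{M_v(s_0+)}f=\sum\Res_a\int_{M_{v_1}(s_0)\times M_{v_2}(s_0)}\frac{f(E_1\otimes\C_a\oplus E_2)}{e(\mathcal N)} .
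\end{equation}
The sum is over decompositions $v=v_1+v_2$ into classes of equal slope with $p_1/r_1>p_2/r_2$. The complex $\mathcal N$ is the off-diagonal part of the tangent complex, and we take the coefficient of $a^{-1}$ at $a=\infty$.

This is the simple wall-crossing formula of \cite{Tha,Moc,KL2}, which applies for the following reason. For a given class only finitely many inequalities matter, so we may move the weights to nearby rational ones. Refine $\mu_{s_0}$ to parabolic Gieseker stability after shifting all weights by a real number $c$. The shift adds a multiple of $cd$ to the Hilbert polynomial, so $c\to\pm\infty$ recovers the two sides of the wall. Each decomposition in \eqref{simple} occurs at one value of $c$. There the semistable stack has a moduli space projective over the Hitchin base \cite{Yok}, and by Lemma~\ref{finite}(i) its strictly polystable points have stabilizer $\C^*$ modulo scalars. The master space of this variation of GIT is therefore Deligne--Mumford and proper over the Hitchin base. Virtual localization on it gives \eqref{simple}.

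Now let $v$ have rank $n$ and degree $d$. As these are coprime, $M_v(0+)$ consists of the objects whose general fibre over $\Pp^1$ is a stable Higgs bundle. These are our flagged quasimaps.

\begin{proposition}\label{abel}
We have
$$\int_{M_v(0+)}f=\frac1n\sum_{v_1+\dots+v_n=v}\Theta(p,\delta)\ \Res_a\int_{M_{v_1}\times\dots\times M_{v_n}}\frac{f(\bigoplus E_i\otimes\C_{a_i})}{e(\mathcal N)},$$
where the $v_i$ have rank one, $p_i=p(v_i)$, $\delta_i=d(v_i)-d/n$, and the integrand is expanded at large $a$.
\end{proposition}

\begin{proof}
In the free associative algebra on the non-empty rank one classes put
$$m_v(s)=\sum_{v_1+\dots+v_r=v}\ \prod_{i=1}^{r-1}\Big([p_i>p_{i+1}]-[\mu_s(v_1+\dots+v_i)>\mu_s(v)]\Big)\ v_1\cdots v_r ,$$
where a bracket is $1$ if the inequality holds and $0$ otherwise. For $r>1$ every coefficient vanishes at large $s$. Otherwise $p_i-p_{i+1}$ and $\sum_{j\le i}(p_j-\bar p)$ would have opposite signs for every $i$, where $\bar p$ is the mean. But the sum of their products is $\sum(p_i-\bar p)^2>0$.

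As $s$ decreases through $s_0$, at most one factor of a given coefficient changes, by Lemma~\ref{finite}(i). The remaining factors are those belonging to the two halves of the word. Hence $m_v$ jumps by $\sum[m_{v_1},m_{v_2}]$, summed as in \eqref{simple}. In particular $m_v(s)$ is a Lie polynomial.

To a Lie monomial in $v_1,\dots,v_r$ assign the corresponding iterated residue of the integral over $\prod M_{v_i}$. Iterated residues of functions with poles on the diagonals satisfy antisymmetry and the Jacobi identity, so this is a well defined linear map on Lie polynomials. By \eqref{simple} and induction it sends $m_v(s)$ to $\int_{M_v(s)}f$. Finally, a Lie polynomial of degree $n$ is unchanged if each word is replaced by $1/n$ times its left-normed bracket. The coefficients of $m_v(0+)$ are the numbers $\Theta(p,\delta)$, and the result follows.
\end{proof}

\section{The limit of the wave function}\label{limit}

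All functions of $a$ in this section are formal sums of homogeneous rational functions of decreasing degrees.

\begin{lemma}\label{action}
The series $S$ and $u_k$ of the Introduction exist and are unique. Their terms are meromorphic in $x$ and have poles in $a$ only on the diagonals. There is a $\ft$-valued series $b=O(a^{-1})$ with
\begin{equation}\label{periods}
S(x+\lambda)-S(x)=a\cdot\lambda+b\cdot\eta(\lambda)\qquad(\lambda\in\Lambda^n),
\end{equation}
where $\eta:\Lambda\to\C$ is given by $\eta(2\pi i)=0$ and $\eta(t)=-1$.
\end{lemma}

\begin{proof}
The Jacobian of the $e_k$ is the Vandermonde determinant. So the equations $H_k(x,y)=e_k(\alpha)$ have a unique solution $y=\alpha+O(\alpha^{-1})$, whose coefficients are polynomials in the $m^2\wp(x_{ij})$. The form $y\cdot dx$ is closed because the $H_k$ commute. The map $x\mapsto-x$ changes its sign and preserves each diagonal of $(\C/\Lambda)^n$, so its residues vanish. It therefore has a unique odd meromorphic primitive $S$. Now \eqref{periods} defines $b$ and $a=\alpha+O(\alpha^{-1})$, and we express $\alpha$ in terms of $a$.
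\end{proof}

Put $S^\eps=S+\frac\eps2\log\det\partial_x\partial_aS$. The Calogero--Moser flows are linear in the coordinates $\partial_aS$, so they preserve the volume form $\det\partial_x\partial_aS\,dx$. This is the transport equation of the WKB method, and it gives
\begin{equation}\label{wkb}
e^{-S^\eps/\eps}H_k(x,\eps\partial_x)\,e^{S^\eps/\eps}=u_k(a)\pmod{\eps^2}.
\end{equation}
There is no question of ordering, since no term of \eqref{ham} contains both $x_i$ and $y_i$.

Let $G(\beta)=\beta\log\beta-\beta$ and $\rho(\beta)=2G(\beta)-G(\beta+m)-G(\beta-m)=-m^2/\beta-\cdots$. For $x$ in an alcove $\A$ put
$$c_{ij}(\A)=\lfloor\re x_{ij}/|\re t|\rfloor+\tfrac12,\qquad \rho_\A=\sum_{i<j}c_{ij}(\A)\,\rho(a_{ij}).$$

\begin{proposition}\label{adiabatic}
The series $R_\A=\eps\log Y_\A$ is regular at $\eps=0$. Modulo $\eps^2$,
$$R_\A+\rho_\A=V/z+S^\eps+O(z),$$
where $V$ is independent of $x$, $z$ and $\A$.
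\end{proposition}

\begin{proof}
\emph{Dependence on $x$.} Equation \eqref{heat} becomes
\begin{equation}\label{riccati}
z\partial_tR+\tfrac12(\nabla R)^2+\tfrac12\eps\nabla^2R=\hbar(\hbar-\eps)\mathcal P .
\end{equation}
The coefficient of $e^{\mu\cdot x+kt}$ in $R$ is found by dividing by $zk+a\cdot\mu+\eps\mu^2/2$ a polynomial in the earlier coefficients with $\mu\ne0$. So the terms with $\mu\ne0$ are regular at $\eps=z=0$, and the others have only a simple pole along $z=0$. At $z=0$ the terms with $\mu\neq0$ are determined by the stationary equation. By \eqref{wkb} for $k=2$ they agree with those of $S^\eps$ modulo $\eps^2$. Hence
$$R_\A+\rho_\A=V_\A/z+V_\A'+S^\eps+O(z),$$
with $V_\A$ and $V'_\A$ independent of $x$.

\emph{Dependence on $\A$.} By \eqref{galilei} we may consider alcoves $\A_-,\A_+$ on the two sides of a wall $v=x_{ij}=0$; for the other walls $a_{ij}$ is shifted by a multiple of $z$. The two-body operator has the eigenfunctions
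$$\varphi_\beta(v)=e^{\beta v/2\eps}\,{}_2F_1\Big(\frac\hbar\eps,1-\frac\hbar\eps;1+\frac\beta\eps;\frac{e^v}{e^v-1}\Big).$$
Apart from the exponential, each term of the expansion in $1/\beta$ is rational in $e^v$. A formal solution of this shape is unique up to a factor, so $\varphi_\beta(v)=C(\beta)\varphi_{-\beta}(-v)$. Let $v\to+\infty$. Gauss's summation formula identifies $C$ with the asymptotic series of
$$\frac{\Gamma(1+\beta/\eps)\,\Gamma(\beta/\eps)}{\Gamma(1+(\beta-\hbar)/\eps)\,\Gamma((\beta+\hbar)/\eps)},$$
and Stirling's formula gives $\eps\log C=\rho$ modulo $\eps^2$.

Give the simple monomial $e^v$ of $\A_-$ height $0$ and the others height $1$. In each positive height $\mathcal P$ is a polynomial in $\cosh(v/2)$. By a contiguous relation, $\cosh(v/2)\varphi_\beta$ is a combination of $\varphi_{\beta\pm\eps}$ with coefficients rational in $\beta$. Solving \eqref{heat} by induction on the height, we see that each component of $Y_{\A_-}$ is a finite combination of the functions $\varphi_{a_{ij}+k\eps}(v)$, $k\in\Z$, times exponentials in the other variables. We may thus re-expand it in $e^{-v}$. By uniqueness the result is $C(a_{ij})Y_{\A_+}$. The two expansions of $S^\eps$ come from one meromorphic function, and $c_{ij}$ increases by $1$ from $\A_-$ to $\A_+$. So $V_\A=V$ and $V'_\A=V'$ do not depend on $\A$.

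\emph{Vanishing of $V'$.} The function obtained from $Y_{-\A}$ by changing the signs of $x$ and $z$ solves the adjoint of \eqref{heat}. So the constant term in $x$ of its product with $Y_\A$ is independent of $t$, and equals $1$. Now $S$ is odd and $\rho_{-\A}=-\rho_\A$. As $z\to0$ the product therefore tends to $e^{2V'/\eps}(\det\partial_x\partial_aS+O(\eps))$. The determinant has constant term $1$ because $\partial_aS-x$ is periodic. Hence $V'=0$ modulo $\eps^2$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{The rank one integrals}

We apply Proposition~\ref{abel} to $\cZ(1)$. A rank one object fixed by $T$ has $\Phi=0$. It is a subsheaf of finite colength in a flagged line bundle $L_i\boxtimes\cO(l_i)$. The positions of these line bundles in the two flags give permutations $w,w'$. For $\re x=|\re t|\lambda$ and $\re x'=|\re t|\lambda'$, the vector $p$ is a positive multiple of the real part of $\xi=wx+w'x'-tl$. So $\Theta(p,\delta)=\Theta(\xi,\delta)$.

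Fixing the determinant restricts $(L_i)$ to a translate of $J$. The diagonal Higgs fields, less the trace, contribute $\hbar^{-(n-1)(g-1)}$. We fix $w,w',l,\delta$, sum over all colengths, and localize for the rotation of $\Pp^1$. The spaces involved are smooth and projective, so we may put $z=0$ at the end. There are three factors.

\paragraph{The line bundles.} Their weight is $e^{\delta\cdot\xi}$. The sheaf of parabolic homomorphisms from the $j$-th to the $i$-th is $L_iL_j^{-1}$ times a line bundle on $\Pp^1$ of Euler characteristic $c_{ij}(\A)+c_{ij}(\A')$, where $\A=w\A_0-tl$ and $\A'=w'\A_0$. For a family $L$ of line bundles on $\Sigma$ with equivariant class $\beta$, Grothendieck--Riemann--Roch gives
$$e(R\Gamma(\Sigma,L))=\exp\int_\Sigma G(\beta+\eps/2).$$
Apply this to $L_iL_j^{-1}$ and $L_iL_j^{-1}K_\Sigma\otimes\C_\hbar$ for $i<j$, and use Serre duality for $i>j$. The signs cancel, and at $z=0$ we find that the line bundles contribute $\exp\int_\Sigma(\rho_\A+\rho_{\A'})(\ba)$ to $1/e(\mathcal N)$.

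\paragraph{The points over $0$ and $\infty$.} Let $\eps^{-1}U(x;a)$ be the logarithm of the series in Theorem~\ref{negut}.

\begin{lemma}
The points over $0$ contribute $\exp\int_\Sigma U\big(\bx;w^{-1}(\ba+lz)\big)$. The points over $\infty$ contribute $\exp\int_\Sigma U(\bx';w'^{-1}\ba)$, with $z$ replaced by $-z$.
\end{lemma}

\begin{proof}
Near $\Sigma\times0$ an invariant parabolic ideal is a nested sequence of effective divisors on $\Sigma$. Taking differences, we identify the fixed loci with products of symmetric powers of $\Sigma$. Pull back to Cartesian powers. The moving parts of the $\Ext$ complexes become sums of line bundles, whose classes are linear in $\ba$ and $\eps$ on the factors and in the diagonals. The weight of the flag is a product over the factors.

The integrand factorizes if the points are divided into two groups and the diagonals joining the groups are set to zero. By the exponential formula, the logarithm of the series is the sum of the terms whose diagonals form a connected graph. Such a product of diagonals is the small diagonal times a power of $\eps$. So the logarithm is the integral over $\Sigma$ of a universal series in $\bx,\ba+lz,\eps,z,\hbar$. The same calculation on $\C$, with tangent weight $\eps$, is the localization formula for the affine Laumon spaces. The universal series is therefore $U$.
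\end{proof}

Put $\G(\bx)=\exp(-\hbar\int_\Sigma\log\Pi(\bx))$. This is an invertible scalar series, equal to $1$ when $\bx=x$. We multiply the three factors and use Theorem~\ref{negut}, \eqref{galilei} and Proposition~\ref{adiabatic}. The terms $\pm V/z$ cancel, and at $z=0$ the integrand on $J$ is
\begin{equation}\label{term}
\hbar^{-(n-1)(g-1)}\,\G(\bx)\G(\bx')\,W(w\bx-tl;\ba)\,W(w'\bx';\ba).
\end{equation}
With $\widetilde\Psi=\Psi/\G$, equation \eqref{glue} now gives the case $h=1$ of
\begin{equation}\label{twoflags}
\langle h\,\widetilde\Psi(\bx)\widetilde\Psi(\bx')\rangle=\tfrac1n\hbar^{-(n-1)(g-1)}K_h(\bx,\bx').
\end{equation}

\subsection{The generators}

Let $\hat y_i$ be the $H_\Sigma$-valued vector field in $\bx$ which multiplies $\exp\int_\Sigma\ba\cdot\bx$ by $\ba_i$. For a function $F$ we have
$$\hat y_i\int_\Sigma F(\bx)=\partial_iF(\bx),\qquad \hat y_iF(\bx)=\eps\,\partial_iF(\bx),$$
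the second because the diagonal of $\Sigma$ has self-intersection $\eps$. So \eqref{wkb} shows that $\hat H_k(\gamma)=\int_\Sigma\gamma H_k(\bx,\hat y)$ acts on $W(w\bx-tl;\ba)$ with eigenvalue $\int_\Sigma\gamma u_k(\ba)$.

Now insert a universal class $f$. At $z=0$ the integrand belonging to $w,w',l,\delta$ does not depend on where $f$ is inserted. If we put $f$ at $\infty$, the factor over $0$ is unchanged. The integrand is then $\G(\bx)W(w\bx-tl;\ba)$ times a series independent of $\bx$. If we put $f$ at $0$, we get the same statement for $\bx'$. So $\hat H_k(\gamma)$ has the same effect on $\cZ(f)/\G(\bx)\G(\bx')$ whether it acts on $\bx$ or on $\bx'$. The $\hat f$ span $A$ and the pairing is non-degenerate, so
$$\big(\hat H_k(\gamma)\widetilde\Psi\big)(\bx)\,\widetilde\Psi(\bx')=\widetilde\Psi(\bx)\,\big(\hat H_k(\gamma)\widetilde\Psi\big)(\bx').$$
By Proposition~\ref{psi} some combination of the coefficients of $\widetilde\Psi(\bx')$ is a unit. Hence there is a unique class $u_k(\gamma)\in A$ with
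\begin{equation}\label{eigen}
\hat H_k(\gamma)\widetilde\Psi=u_k(\gamma)\widetilde\Psi .
\end{equation}
Applying these operators to the case $h=1$ proves \eqref{twoflags} for all $h$. Put $\bx=x$ and $\bx'=x'$, multiply by $\prod(x_{ij}x_{ij}')^{2g-2}$ and let $x,x'\to0$. By Proposition~\ref{psi} the left side tends to $P(0)^2\langle h\rangle$ in each order of $q$. The maximum principle allows us to exchange this limit with the sum over powers of $q$. With \eqref{P0} this proves (b).

We turn to (a). The weights are less than $\frac14$, so $\Theta\ne0$ forces $-l\cdot\delta\ge0$, with equality only for $l=0$. The terms of order $q^0$ therefore have $E=\bigoplus L_i\boxtimes\cO$, with Chern roots $\ba$. At $q=0$ the function $u_k(a)$ is the value of $H_k$ at $\wp=1/12$ and $y=a$, as one sees by letting the $x_{ij}$ tend to infinity. Let $f_0$ be the universal class described in (a). Applying $\hat H_k(\gamma)$ thus has the same effect modulo $q$ as replacing $f$ by $f_0f$. By \eqref{glue} and Proposition~\ref{psi}, $u_k(\gamma)\equiv f_0$. These classes differ from $\int_\Sigma\gamma c_k$ by combinations of lower Chern classes. By Markman's theorem and Nakayama's lemma the $u_k(\gamma)$ generate $A$.

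Finally insert $f=\int_\Sigma\ch_2=-\theta/n$ at $0$. On a fixed locus it equals $\frac12\int_\Sigma(\ba+lz)^2-zk$, where $k$ is the colength of $E$ over $0$. So it acts as $-z\partial_t$ on $\G\exp\int_\Sigma R_{\A_0}$. By \eqref{riccati}, at $z=0$ this multiplies \eqref{term} by $-\int_\Sigma u_2(\ba)$ plus an element of $\hbar\C[[q]]$. The same holds with any other universal class inserted at $\infty$, so $\hat f+u_2(1)\in\hbar\C[[q]]$. On the other hand $f$ has degree two. Localization and \eqref{cosection} then give $\hat f-f\in\hbar\C[[q]]$, as in Subsection~\ref{quasi}. This completes the proof of Theorem~\ref{main}.\qed

\section{Consequences}

\subsection{Proof of Theorem~\ref{vacua}}

Choose monomials which form a basis of $A$. Their Gram matrix is invertible for small $q$, and by Theorem~\ref{main} the structure constants converge there. Letting $\bx'=x'\to0$ in \eqref{twoflags}, we see that $\widetilde\Psi$ is meromorphic in $x$. By \eqref{kernel} it is multiplied by $\chi(\sum\lambda_i)$ under translation by $\lambda\in\Lambda^n$. We project it to $A'$.

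Over a dense open set of positions, $X_u$ is an unramified covering with $n!$ sheets $y(x)$. On each sheet \eqref{wkb} provides a local solution of \eqref{eigen},
$$W_y=\exp\int_\Sigma\Big(\int^{\bx}y\cdot dx+\frac\eps2\log\det\frac{\partial y}{\partial u}\Big),$$
evaluated at $(\bu,m)$. We claim that every solution is a combination of the $W_y$ with constant coefficients in $A'$.

The equations with $\gamma=\sigma$ read $H_k(x,\partial/\partial x^{(2)})\widetilde\Psi=u_k(\sigma)\widetilde\Psi$. They split a solution into terms $F_yW_y$ with $F_y$ polynomial in $x^{(2)}$, and each term solves all the equations. The equations for $F_y$ have no constant term in $\hat y$. Their linear part is $\sum_i\partial_{y_i}H_k\,\hat y_i$, and the matrix $(\partial_{y_i}H_k)$ is invertible on $\ft$. Taking $\gamma$ of degree $2$, $1$ and $0$ in turn shows that $F_y$ is independent of $x^{(2)}$, $x^{(1)}$ and $x$. This proves the claim.

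By Proposition~\ref{psi} some $F_y$ is a unit. Since $X_u$ is connected, every loop $c$ is homologous to one based on this sheet and lying over the unramified set. Continuation along it multiplies $W_y$ by $\exp\int_\Sigma I_c(\bu,m)$, as the determinant occurs to the integral power $1-g$. It multiplies $\widetilde\Psi$ by $\chi(c)$. The theorem follows.\qed

\subsection{Modularity}

Give $u_k(\gamma)$ weight $k$, and show the dependence on the degree by writing $\langle h\rangle_d(\tau)$.

\begin{corollary}\label{modular}
Let $h$ be a monomial of weight $\dim\M+k$. Then $\langle h\rangle_d$ is a holomorphic modular form of weight $k$ for $\Gamma_1(n)$; in particular it vanishes if $k<0$. For $\left(\begin{smallmatrix}\alpha&\beta\\c&e\end{smallmatrix}\right)\in\Gamma_0(n)$,
$$\langle h\rangle_{ed}\Big(\frac{\alpha\tau+\beta}{c\tau+e}\Big)=(c\tau+e)^k\langle h\rangle_d(\tau).$$
\end{corollary}

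\begin{proof}
Put $\xi=wx+w'x'$. By \eqref{periods} the integrand of \eqref{kernel} is $e^{-tl\cdot\delta}\mathcal J$, where
$$\mathcal J=h\,W(wx)\,W(w'x')\exp\int_\Sigma l\cdot b .$$
Each homogeneous term of $\mathcal J$ is $e^{\delta\cdot\xi}$ times a polynomial $Q(\delta,l)$. Summing geometric series gives
\begin{equation}\label{kron}
\sum_{l,\delta}\Theta(\xi-tl,\delta)\,e^{\delta\cdot(\xi-tl)}Q(\delta,l)=Q(\partial_\xi,\partial_\nu)\prod_{i=1}^{n-1}F_i(\xi_i-\xi_{i+1},\nu_1+\dots+\nu_i)\Big|_{\nu=0}.
\end{equation}
Here $F_i(\,\cdot\,,\nu)$ is Kronecker's function: it has simple poles on $\Lambda$, residue $1$ at $0$, and multiplier $\chi^ie^{-\nu\eta}$.

By Legendre's relation $\eta$ is the quasi-period map of $\zeta(x)-\kappa x$ for one value of $\kappa$. For any $\kappa$ we may use this quasi-period map to define $a,b$ by \eqref{periods}, and $K_h$ by the right side of \eqref{kron}. We show that $K_h$ is independent of $\kappa$. We have $\partial_\kappa a=b$. The Berezinian of a substitution $\ba\mapsto\phi(\ba)$ in $H_\Sigma\otimes\ft$ is $\exp\int_\Sigma\eps\log\det\phi'$. So $\mathcal J$ transforms as a density, and $\partial_\kappa\mathcal J=-\operatorname{div}(b\mathcal J)$. On the other hand $\partial_\kappa$ multiplies $\prod F_i$ by $\xi\cdot\nu$. In \eqref{kron} this has the effect of adding
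$$\partial_\delta\cdot\partial_l\,\mathcal J=\partial_\delta\cdot\Big(\mathcal J\int_\Sigma b\Big),$$
which cancels the $\delta$-component of the divergence. The other components are killed by $\Res_a\int_J$.

Take $\kappa=0$. The formula of Theorem~\ref{main} then depends only on the pair $(\Lambda,\chi)$. The Laurent coefficients at the origin of $S$ and the $F_i$ are modular forms for $\Gamma_1(n)$, and so are the coefficients of $u_k$ and $b$. Rescale $\Lambda$ and $x$ by $r$, and $\ba$ by $r^{-1}$. Then $h$ contributes $r^{-\dim\M-k}$. The residue and $\prod F_i$ contribute $r^{1-n}$ each, the integral over $J$ contributes $r^{2g(n-1)}$, and the Vandermonde factors contribute $r^{n(n-1)(2g-2)}$. The total is $r^{-k}$. Finally, the given matrix replaces $\Lambda$ by $\Lambda/(c\tau+e)$, and in the new basis $\chi$ is the character belonging to the degree $ed$.
\end{proof}

\subsection{An example}

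Let $n=g=2$. Write $x=x_{12}$ and $a=a_1$, and take $\kappa=0$. Then
$$S=ax-\frac{m^2\zeta(x)}{2a}-\frac{m^4\wp'(x)}{48a^3}+\cdots .$$
For $u=u_2(1)$ and $v=u_2(\sigma)$, Theorem~\ref{main} gives
$$\langle u^3\rangle=\frac3{\hbar^3},\quad\langle u^2v\rangle=\frac1{\hbar^2},\quad\langle u^4\rangle=0,\quad
\langle u^3v\rangle=-\frac{3\wp(t/2)}{2\hbar}=-\frac{1+24q+24q^2+96q^3+\cdots}{8\hbar}.$$
At $q=0$ these can be checked independently. In terms of Newstead's classes, $u=\alpha/2+\hbar/6$ and $v=-\beta/4+\hbar^2/12$. We localize to the two fixed components, using the restrictions calculated in Chapter 6 of \cite{Hau}. The integrals of $\alpha^3$, $\alpha^2\beta$, $\alpha^4$ and $\alpha^3\beta$ come out as $24\hbar^{-3}$, $-16\hbar^{-2}$, $-32\hbar^{-2}$ and $28\hbar^{-1}$. These reproduce all four constant terms.

\section{Conclusion}

Theorem~\ref{main} determines $A$ as a Frobenius algebra in every rank. By \eqref{eigen} its generators are the Calogero--Moser Hamiltonians, and the class of a flag is their common eigenfunction.

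We have left three questions open. We have not proved the converse of Theorem~\ref{vacua}, nor described the vacua over singular level sets. Apart from the divisor, we have expressed the generators in a classical basis only modulo $q$. Finally, for fixed determinant we have not treated the part of the cohomology on which $\Gamma$ acts non-trivially.

\end{document}
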